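\documentclass[10pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\mathrm{ad}^0}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sen}{\mathrm{Sen}}
\newcommand{\h}{\mathrm{H}}
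\newcommand{\rb}{\bar r}
\newcommand{\rhob}{\bar\rho}

\title{Rigidity of base change in all weights via $(\varphi,\Gamma)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a CM field. In a fixed level, all but finitely many cohomological cusp forms on $\GL_2/F$ are expected to come from base change or automorphic induction. We study this problem inside one mod $p$ congruence class, allowing every weight and every slope. For a generic class coming from the totally real subfield, we show that if finitely many mod $p$ Selmer groups vanish, then every form in the class is a twist of a base change, and that this vanishing can always be achieved by raising the level. We also show that over any number field with a complex place, level raising can fail in all weights simultaneously. Both results rest on a constraint, independent of the weight, on the semistable lifts of a reducible mod $p$ representation of $G_{\Qp}$.
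\end{abstract}

\setcounter{tocdepth}{2}
{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Context}
Let $F$ be an imaginary CM field, with maximal totally real subfield $F^+$ of degree $g$. There are two systematic sources of cohomological cusp forms on $\GL_2/F$: twists of base changes from $F^+$, and automorphic inductions of Hecke characters. The remaining forms are called \emph{genuine}, and computations have found very few of them \cite{FGT,RS}. Finis, Grunewald and Tirao ask whether, for a given Bianchi group, they occur in only finitely many weights \cite[\S1.2]{FGT}. Marshall has suggested the same finiteness at any fixed level over any number field \cite{Mar}.

Progress on this problem has been of two kinds.
\begin{itemize}\setlength{\itemsep}{0pt}
\item One can bound the number of all forms. By a theorem of Fu \cite{Fu}, there are $O(k^{2g-1})$ in parallel weight $k$. Base change accounts for about $k^g$ of these, so even when $g=1$ the bound leaves room for a positive proportion of genuine forms.
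\item One can study a single $p$-adic family. Calegari and Mazur \cite{CM} and Serban \cite{Ser} exhibit nearly ordinary Bianchi families with only finitely many classical points.
\end{itemize}
Between one family and the whole space lies a \emph{congruence class}: the forms of all weights with a given mod $p$ Galois representation. The slopes in such a class need not be bounded, so it is not controlled by any one of these families. To our knowledge, the finiteness problem has not been decided for any class whose mod $p$ representation is irreducible. We decide it for a large supply of such classes, over every CM field.

\subsection{Congruence classes and level raising}\label{sec:defs}
Let $\F$ be a finite field of characteristic $p$, and $\omega$ the mod $p$ cyclotomic character. We call $\rb:G_{\Qp}\to\GL_2(\F)$ \emph{generic} if it is a non-split extension
\[
\rb=\begin{pmatrix}\chi_1&*\\0&\chi_2\end{pmatrix},\qquad \chi_1\chi_2^{-1}|_{I_p}=\omega^a,\quad 2\le a\le p-3 .
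\]
We call a $p$-adic representation of $G_{\Qp}$ \emph{admissible} if some twist of it becomes semistable over $\Qp(\mu_p)$. This includes crystalline representations of all weights.

Let $L$ be a number field in which $p\geq 7$ splits completely, and $S$ a finite set of places containing those above $p\infty$. We call $\rhob:G_{L,S}\to\GL_2(\F)$ \emph{generic} if:
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(G1)] the image of $\rhob$ contains $\SL_2(\F)$;
\item[(G2)] $\rhob|_{G_{L_v}}$ is generic for all $v|p$;
\item[(G3)] $\h^0(L_v,\ad\rhob(1))=0$ for all $v\in S$ with $v\nmid p\infty$.
\end{itemize}
A prime $v\notin S$, of norm $q_v$, is a \emph{level-raising prime} if $q_v\not\equiv\pm1\pmod p$ and the eigenvalues of $\rhob(\mathrm{Frob}_v)$ have ratio $q_v$. For a finite set $Q$ of such primes, a lift $\rho$ of $\rhob$ has \emph{type $Q$} if it is unramified outside $S\cup Q$ and
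\begin{equation}\label{eq:st}
q_v\cdot(\mathrm{tr}\,\rho(\sigma_v))^2=(1+q_v)^2\det\rho(\sigma_v)
\end{equation}
for every $v\in Q$ and every lift $\sigma_v$ of Frobenius. A $p$-adic lift is \emph{admissible} if it is admissible at each $v|p$.

When $L=F$, let $\cS(\rhob,Q)$ be the set of regular algebraic cuspidal automorphic representations $\pi$ of $\GL_2(\mathbf{A}_F)$, \emph{of arbitrary weight}, such that
\begin{itemize}\setlength{\itemsep}{0pt}
\item the mod $p$ Galois representation of $\pi$ is $\rhob$;
\item $\pi$ is unramified outside $S\cup Q$, and is a twist of Steinberg at each prime of $Q$;
\item for $v|p$, the representation $\pi_v$ has a non-zero vector fixed by the pro-$p$ Iwahori subgroup.
\end{itemize}

\subsection{Methods and results}
Suppose first that $\rhob$ extends to $G_{F^+}$, and let $\chi$ be the quadratic character of $F/F^+$. Sets of places of $F^+$ will also denote the sets of places of $F$ above them. To $Q$ we attach $p^g$ Selmer groups for $\ad\rhob\otimes\chi$, and we call $Q$ \emph{transverse} if they all vanish (Definition \ref{def:transverse}). In \S\ref{sec:rigidity} we prove:

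\begin{thmintro}\label{thm:A}
Let $F$ be an imaginary CM field in which $p\ge7$ splits completely. Let $\rhob:G_{F^+,S}\to\GL_2(\F)$ be totally odd, where $S$ contains the places ramified in $F$, and suppose that $\rhob|_{G_F}$ is generic. Let $Q$ denote a finite set of level-raising primes of $F^+$ that split in $F$.
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(i)] If $Q$ is transverse, then every $\pi\in\cS(\rhob|_{G_F},Q)$ is a twist of a base change from $F^+$.
\item[(ii)] Transverse sets $Q$ exist, and can be chosen to avoid any given finite set of primes.
\end{itemize}
\end{thmintro}

\begin{remark*}
If $\rhob$ is modular, these classes are infinite, even up to twist. Indeed, by \cite{BLGG,Gee} there is a nearly ordinary Hilbert eigenform of parallel weight two lifting $\rhob$ that is unramified outside $S\cup Q$, Steinberg at $Q$, and a tamely ramified principal series above $p$. One can then move in its Hida family and apply base change.
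\end{remark*}

The remark uses that over a totally real field, the level can be raised at any set of level-raising primes. Over other fields one might hope to recover this by allowing the weight to change. In \S\ref{sec:failure} we show that this is impossible.

\begin{thmintro}\label{thm:B}
Let $L$ be a number field with a complex place, in which $p\ge7$ splits completely, and let $\rhob:G_{L,S}\to\GL_2(\F)$ be generic. There is a finite set $Q$ of level-raising primes, avoiding any given finite set, such that $\rhob$ has no admissible lift of type $Q$, for any Hodge--Tate weights and any coefficient field. If $L$ is CM, then $\cS(\rhob,Q)$ is empty.
\end{thmintro}

\begin{example*}
Let $\rhob$ be the mod $17$ representation of Ramanujan's $\Delta$. Its image contains $\SL_2(\F_{17})$ \cite{SD}. As $\tau(17)=-6905934$ is prime to $17$, it is ordinary, with $a=11$. It is locally non-split because there is no cusp form of level one and weight $6$ \cite{Gro}. It is unramified outside $17$, so it stays generic over every field in which $17$ splits completely. Both theorems therefore apply to it over $\Q(\zeta_{16})$, for instance; (G3) holds at the prime above $2$ since $\tau(2)^2\not\equiv 3^2\cdot 2^{10}\pmod{17}$.
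\end{example*}

Both theorems come from the following local statement, which we make precise in Theorem \ref{thm:local}.

\begin{thmintro}\label{thm:C}
Let $p\ge5$ and let $\rb:G_{\Qp}\to\GL_2(\F)$ be generic. Every admissible lift of $\rb$ is reducible modulo $p$, however ramified its coefficient ring. Moreover there are $p$ planes in the three-dimensional space $\h^1(\Qp,\ad\rb)$ such that, for any two admissible lifts with the same determinant and Sen weights, the leading term of their difference lies in one of these planes.
\end{thmintro}

To prove this, we construct the universal deformation of $\rb$ as a $(\varphi,\Gamma)$-module with a large radius of overconvergence. On a suitable circle, the action of $\Gamma$ reduces to a differential equation in characteristic $p$. A crystalline period gives a Laurent polynomial solution, and the existence of such a solution restricts the equation in a way that does not involve the weight.

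For Theorem \ref{thm:A}, we apply this to the Galois representations of $\pi$ and of its conjugate $\pi^c$. By purity, the gaps between their Hodge--Tate weights agree, so their difference gives a class in one of the $p^g$ Selmer groups.

\subsection{A note on assumptions}
We do not settle the finiteness question for an entire level: that would require treating every congruence class, including Eisenstein and non-generic ones. We also do not allow wild level at $p$. The sets $Q$ that we construct are not explicit. However, Theorem \ref{thm:A}(i) applies to any given level, including $Q=\varnothing$. If $F$ is imaginary quadratic and the group $H_Q$ of \S\ref{sec:aux} has its minimal dimension, which is one, transversality asks only that a certain point of $\mathbf{P}^1(\F)$ lies outside $\F_p$.

To pass from Galois representations to automorphic forms we use local-global compatibility at $p$, from the preprint \cite{AHTW}. Our statements about Galois representations do not depend on it.

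\subsection{Comparison to the literature}
The closest earlier work is that of Calegari and Mazur. In \cite[Thm.\ 1.5]{CM} they use Ramakrishna's auxiliary primes \cite{Ram} to construct nearly ordinary families over imaginary quadratic fields with only finitely many specialisations of parallel weight. The idea of moving a global tangent space away from the directions allowed by purity is theirs. What is new here is the local theorem, which replaces ordinarity and applies to all slopes at once.

Lemma \ref{lem:raise} is the two-prime argument of Khare, Larsen and Ramakrishna \cite{KLR}. We include a proof because we need it over number fields and for a twisted adjoint module. Calegari \cite{Cal} has constructed residual representations with no geometric deformations by exploiting evenness at real places, a mechanism that is unavailable over CM fields.

On the local side, the slopes of crystalline lifts of very generic reducible representations are described by the ghost conjecture, proved by Liu, Truong, Xiao and Zhao \cite{LTXZ}; we do not use this. The successive approximation in \S\ref{sec:module} is an explicit calculation in the Herr complex \cite{Her}. The principle behind \S\ref{sec:dwork}, that a solvable $p$-adic differential equation cannot have a large semisimple leading term, goes back to Dwork and Robba (see \cite[Ch.\ 6]{Ked}).

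\section{Preliminaries}

\subsection{Global notation}\label{sec:global}
Let $W=W(\F)$. We write $E$ for a finite extension of $W[1/p]$, which we enlarge freely, with ring of integers $\cO$, maximal ideal $\m=(\varpi)$ and residue field $\F_E$. We normalise $v_p(p)=1$.

Since $p$ is odd, every lift of a two-dimensional residual representation has a unique twist, by a character congruent to $1$, whose determinant is the Teichm\"uller lift of the residual determinant. We call such lifts \emph{normalised}. Normalising preserves type $Q$ and admissibility. All our deformation rings classify normalised lifts.

Fix $\overline{\Q}_p\cong\mathbf{C}$. Let $\pi$ be a regular algebraic cuspidal representation of $\GL_2(\mathbf{A}_F)$, of weight $(\lambda_{\tau,1},\lambda_{\tau,2})_\tau$, with Galois representation $r_\pi$ \cite{HLTT,Sch}. We use three facts.
\begin{itemize}\setlength{\itemsep}{0pt}
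\item For $v\nmid p$, the Weil--Deligne representation of $r_\pi$ at $v$ agrees with the parameter of $\pi_v$ up to semisimplification, and $r_\pi$ is unramified at $v$ if $\pi_v$ is \cite{Var}.
\item For $v|p$, the representation $r_\pi$ is de Rham at $v$, with Hodge--Tate weights $\{\lambda_{\tau,1}+1,\lambda_{\tau,2}\}$, and its Weil--Deligne representation agrees with the parameter of $\pi_v$ up to semisimplification \cite[Thm.\ 1.2.1]{AHTW}.
\item The difference $\lambda_{\tau,1}-\lambda_{\tau,2}$ is the same for $\tau$ and its complex conjugate \cite[Lem.\ 4.9]{Clo}.
\end{itemize}
If $v|p$ and $\pi_v$ has pro-$p$ Iwahori invariants, its semisimplified parameter is a sum of tame characters, and so is unramified over $\Qp(\mu_p)$. We deduce:

\begin{lemma}\label{lem:aut}
If $\pi\in\cS(\rhob,Q)$, then $r_\pi$ is an admissible lift of $\rhob$ of type $Q$, and the gap between its Hodge--Tate weights is the same at $v$ and at $v^c$, for each $v|p$.
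\end{lemma}

\subsection{Local notation at $p$}
Let $p\ge5$. Write $\Gamma=\Gal(\Qp(\mu_{p^\infty})/\Qp)=\mu_{p-1}\times(1+p\Zp)$, and let $\gamma\in\Gamma$ correspond to $1+p$. The formal multiplicative group is isomorphic to the Lubin--Tate group of $t^p+pt$. We use the resulting co-ordinate $t$ for $(\varphi,\Gamma)$-modules, and put $z=t^{p-1}$. Thus
\[
\varphi(t)=t(z+p),\qquad \delta(t)=\delta t\quad(\delta\in\mu_{p-1}).
\]
Let $\Lambda(t)$ be the logarithm of this group, so $\varphi\Lambda=p\Lambda$ and $\gamma\Lambda=(1+p)\Lambda$. Let $t_n$ be the torsion point corresponding to $\zeta_{p^n}$, for a compatible system of roots of unity. Then $t_1^{p-1}=-p$.

\begin{lemma}\label{lem:gamma}
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(i)] For $n\in\Z$, we have $(\gamma-1)t^n\in n(z+p)t^n+(p,z)^2\,t^n\Zp[[z]]$.
\item[(ii)] Modulo $p$, we have $(\gamma-1)z^{-1}=1-z+O(z^2)$.
\end{itemize}
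\end{lemma}
\begin{proof}
The series $\gamma(t)$ is the sum of $t$ and $\varphi(t)$ in the formal group, so
\[
\gamma(t)=t+\varphi(t)/\Lambda'(t)+O(\varphi(t)^2).
\]
As $\gamma$ commutes with $\mu_{p-1}$, the quotient $\gamma(t)/t$ is a power series in $z$. Hence it lies in $1+(z+p)(1+z\Zp[[z]])$, giving (i). Differentiating $\varphi\Lambda=p\Lambda$ gives $\Lambda'(t)=(1+z)\Lambda'(\varphi(t))$. So modulo $p$ we have $\gamma(t)/t=1+z-z^2+O(z^3)$. Part (ii) follows, since $\gamma(z^{-1})=z^{-1}(\gamma(t)/t)^{1-p}$.
\end{proof}

\subsection{$(\varphi,\Gamma)$-modules}
We describe a $(\varphi,\Gamma)$-module by the matrices $P$ and $G$ of $\varphi$ and $\gamma$ in a basis. These operators commute precisely when
\begin{equation}\label{eq:comm}
P\varphi(G)=G\gamma(P).
\end{equation}
We recall the results that we need.
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(P1)] Let $R$ be a complete Noetherian local $\Zp$-algebra with finite residue field. Free \'etale $(\varphi,\Gamma)$-modules over $\varprojlim (R/\m_R^n)((t))$ are equivalent to representations of $G_{\Qp}$ on finite free $R$-modules, compatibly with change of $R$ \cite{Fon,Dee}.
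\item[(P2)] The $(\varphi,\Gamma)$-module of an $E$-representation $V$ has a unique overconvergent \'etale descent \cite{CC}. Write $D^\dagger_{\rm rig}(V)$ for its extension to the Robba ring.
\item[(P3)] We have $D_{\rm cris}(V|_{G_{\Qp(\mu_p)}})=D_{\rm rig}^\dagger(V)[1/\Lambda]^{\gamma=1}$, compatibly with $\varphi$ and tensor products \cite[Thm.\ 3.6]{Ber}.
\item[(P4)] For $n\gg0$, the specialisation of the overconvergent module at $t=t_n$ is Sen's module of $V$ over $\Qp(\mu_{p^n})$ \cite[\S5]{Ber}.
\item[(P5)] In a rigid analytic family of representations, the coefficients of the Sen polynomial are analytic functions \cite{Sen,BC}.
\end{itemize}
If $r$ is two-dimensional with Sen weights $\theta_1,\theta_2$, put $\Sen(r)=(\theta_1-\theta_2)^2/4$. This is invariant under twisting.

\section{The universal $(\varphi,\Gamma)$-module}\label{sec:module}
Fix a generic $\rb$, and put $b=p-1-a$, so that $2\le b\le p-3$. Let
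\[
R=W[[u,\ell,y]],\qquad I=(p,\ell,y),\qquad A=\varprojlim (R/I^m)((t)).
\]
The $(\varphi,\Gamma)$-module of $\chi_i$ has a basis on which $\varphi$ acts by some $m_i\in\F^\times$ and $\Gamma$ by a power $\omega^{a_i}$, with $a_1-a_2\equiv a \pmod{p-1}$. Put
\[
\mu_1=[m_1](1+u),\qquad \mu_2=[m_2](1+u)^{-1},\qquad P_0=\mathrm{diag}(\mu_1,\mu_2).
\]
Define units $\nu=-\mu_1\mu_2/(ab)$, $\alpha=a/\mu_2$ and $\beta=\nu b/\mu_1$, so that $\alpha\beta=-1$. Write $e_{ij}$ for the elementary $2\times2$ matrices, and $H=e_{11}-e_{22}$.

\subsection{Depth and degree}
\begin{definition}
Let $c\in I^m\smallsetminus I^{m+1}$. The \emph{depth} and \emph{degree} of the term $c\,t^ne_{ij}$ are
\[
w=(p-1)m+(j-i)a\qquad\text{and}\qquad d=\frac{w+n}{p-1}.
\]
For $w\ge0$, let $\cM(w)\subset M_2(A)$ be the set of matrices all of whose non-zero terms have depth $\ge w$ and integral degree. For $d\in\mathbf{R}$, let $\cM(w,d)$ be the subset where all these degrees are $\ge d$.
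\end{definition}

Multiplication by $z$ or by $p$ raises the degree by one. Using Lemma \ref{lem:gamma}(i), we get
\begin{equation}\label{eq:filt}
\cM(w,d)\,\cM(w',d')\subset\cM(w+w',d+d'),\qquad(\gamma-1)\cM(w,d)\subset\cM(w,d+1).
\end{equation}
Since $\varphi(t^n)=t^{pn}(1+p/z)^n$, and $p/z$ has degree $0$, we also have
\begin{equation}\label{eq:phi}
Y\in\cM(w)\cap t^nM_2(R[[t]])\ \Longrightarrow\ Y\in\cM\big(w,\tfrac{w+n}{p-1}\big),\quad \varphi(Y)\in\cM\big(w,\tfrac{w+pn}{p-1}\big).
\end{equation}
The depths that occur are congruent to $0$, $a$ or $b$ modulo $p-1$. As $a-b$ is even, distinct depths differ by at least $2$. In particular $2p-1$ is not a depth.

Each $I^m/I^{m+1}$ is a finite free module over $B=\F[[u]]$. Thus $\cM(w)/\cM(w+1)$ is a finite direct sum of copies of $t^{-w}B((z))$, on which $\varphi$ and $\gamma$ act through their reductions modulo $p$.

\subsection{The linearised equation}
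\begin{lemma}\label{lem:linear}
Let $\mu,\mu'\in B^\times$, let $n\not\equiv-1\pmod{p-1}$, and let $f\in t^nB[[z]]$. There are $X,Y\in t^nB((z))$ with
\[
f=(\gamma-1)X-(\mu\varphi-\mu')Y
\]
and the following properties.
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(i)] We have $X\in t^nz^{-2}B[[z]]$ and $\varphi(Y)\in t^nz^{-1}B[[z]]$.
\item[(ii)] If $n\ge1-p$, then $X\in t^nz^{-1}B[[z]]$, $\varphi(Y)\in t^nB[[z]]$ and $Y\in tB[[t]]$.
\item[(iii)] If $n>0$, then $X=0$ and $Y\equiv f/\mu'\pmod{t^nz}$.
\end{itemize}
\end{lemma}
\begin{proof}
If $n>0$, invert $\mu'-\mu\varphi$ by a geometric series. If $n\le0$, it suffices to cancel the leading term of $f$ and replace $n$ by $n+p-1$. When $n\not\equiv-1\pmod p$, we can do this with a multiple of $X=t^nz^{-1}$, since
\[
(\gamma-1)(t^nz^{-1})=(n+1)t^n+O(t^nz).
\]
As $n\neq-1$, this covers all exponents in the range $1-p\le n\le0$, and proves (ii).

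Otherwise $n=pm+p-1$ with $m\le-2$. Take $X=\mu t^{pm}z^{-1}=\mu t^nz^{-2}$ and $Y=t^m$, so $\varphi(Y)=t^nz^{-1}$. Since $\gamma(t^{pm})=t^{pm}(1+O(z^p))$, Lemma \ref{lem:gamma}(ii) gives
\[
(\gamma-1)X-(\mu\varphi-\mu')Y=-\mu t^n+\mu't^m+O(t^nz).
\]
Here $m-n$ is a positive multiple of $p-1$. So a multiple of $(X,Y)$ cancels the leading term.
\end{proof}

\subsection{Construction of the module}
Put
\[
\Phi=\ell H+\alpha t^be_{12}+\beta y\,t^ae_{21}.
\]
Each of its terms has degree one.

\begin{proposition}\label{prop:PG}
There are $P,G\in\cM(0)$ satisfying \eqref{eq:comm} such that:
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(i)] $P=P_0+\sum_{w>0}X_w$, with $X_w\in\cM(w,-w/2)$;
\item[(ii)] $G=1+\Phi+\sum_{w>0}Y_w$, with $Y_w\in\cM\big(w,\max(2,\tfrac{w}{2p})\big)$;
\item[(iii)] $P_{12}\equiv t^{-a}\pmod I$ and $P_{21}\equiv\nu y\,t^{-b}\pmod{I^2}$;
\item[(iv)] modulo $(y)+I^2$, we have $G_{21}=0$, $P_{ii}=\mu_i$, $G_{11}=1+\ell$ and $G_{22}=1-\ell$.
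\end{itemize}
\end{proposition}

\begin{proof}
Let $c(w)=\max\big(0,\tfrac12(w-2p+2)\big)$. For a depth $w>0$, define:
\begin{itemize}\setlength{\itemsep}{0pt}
\item an \emph{$X$-term of index $w$} to be an element of $\cM(w,-c(w))$;
\item a \emph{$Y$-term of index $w$} to be an element $Y\in\cM\big(w,\tfrac{w+1-c(w)}{p}\big)$ with $\varphi(Y)\in\cM(w,1-c(w))$.
\end{itemize}
Degrees are integers, so every $Y$-term lies in $\cM(w,1)$. If $w>p-1$, it lies in $\cM(w,\max(2,\frac w{2p}))$.

Start from
\[
P=P_0+t^{-a}e_{12}+\nu y\,t^{-b}e_{21},\qquad G=1+\ell H.
\]
Here we have added $X$-terms of indices $a$ and $b$ to $P_0$, and a $Y$-term of index $p-1$ to $1$. We run through the positive depths $w$ in increasing order. At stage $w$ we assume that the error $\mathcal{E}=P\varphi(G)-G\gamma(P)$ lies in $\cM(w)$, and we add terms of index $w$ to move it into $\cM(w+1)$.

Let $X$ and $Y$ run over the terms already present, of indices $i$ and $j$. By \eqref{eq:filt}, $\mathcal{E}$ is a sum of elements
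\begin{gather*}
X-\gamma(X)\in\cM(i,1-c(i)),\qquad P_0\varphi(Y)-YP_0\in\cM(j,1-c(j)),\\
X\varphi(Y)-Y\gamma(X)\in\cM(i+j,\,1-c(i)-c(j)).
\end{gather*}
If $w\le2p-2$, all the values of $c$ here vanish, so $\mathcal{E}\in\cM(w,1)$. If $w\ge2p$, then $i,j\le w-2$, so $c(i),c(j)\le c(w)-1$. Modulo $\cM(w+1)$ we only need the products with $i+j\le w$, and for these $c(i)+c(j)\le c(w)-1$ as well. So in this case
\[
\mathcal{E}\in\cM(w,2-c(w))+\cM(w+1).
\]

Adding $X,Y\in\cM(w)$ to $P,G$ changes the $(k,l)$ entry of $\mathcal{E}$, modulo $\cM(w+1)$, by
\[
-(\gamma-1)X_{kl}+(\mu_k\varphi-\mu_l)Y_{kl}.
\]
Apply Lemma \ref{lem:linear} to each component of the class of $\mathcal{E}$ in $\cM(w)/\cM(w+1)$. Its exponents are congruent to $0$, $-a$ or $-b$, hence not to $-1$, modulo $p-1$. If $w\le2p-2$, they are at least $p-1-w\ge1-p$, and we use part (ii) of the lemma; otherwise we use part (i). Lift the solutions without changing their $t$-adic orders. In both cases $X\in\cM(w,-c(w))$, and the order $n$ of $Y$ satisfies $\frac{w+pn}{p-1}\ge1-c(w)$. This inequality is equivalent to $\frac{w+n}{p-1}\ge\frac{w+1-c(w)}p$, so $Y$ is a $Y$-term by \eqref{eq:phi}. This completes the induction. The limit satisfies \eqref{eq:comm} and (i).

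It remains to look at the stages $w\le p-1$. At depths $a$ and $b$, the errors are
\[
-(\gamma-1)t^{-a}e_{12}=a\,t^b(1+O(z))e_{12},\qquad -(\gamma-1)\nu y\,t^{-b}e_{21}=\nu b\,y\,t^a(1+O(z))e_{21}.
\]
By Lemma \ref{lem:linear}(iii), we leave $P$ unchanged and add $\alpha t^b(1+O(z))e_{12}$ and $\beta y\,t^a(1+O(z))e_{21}$ to $G$. At depth $p-1$, the term $\ell H$ contributes no error, as it commutes with $P_0$. The error comes from products of off-diagonal terms, so is a multiple of $y$. We may therefore take both corrections to be multiples of $y$. By Lemma \ref{lem:linear}(ii) the correction to $G$ is also a multiple of $z$, so has degree $\ge2$. This proves (ii), (iii) and (iv).
\end{proof}

\subsection{Universality}
Let $\varphi$ and $\gamma$ act on $A^2$ through $P$ and $G$, and let $\delta\in\mu_{p-1}$ act through $\mathrm{diag}(\delta^{a_1},\delta^{a_2})$. The integrality of degrees says that $\delta$ commutes with $\varphi$ and $\gamma$. As $G\in1+\cM(0,1)$, it follows from \eqref{eq:filt} that the matrix of $\gamma^{p^n}$ lies in $1+\cM(0,n+1)$, so the action extends continuously to $\Gamma$. The matrix $P$ is invertible. By (P1) we obtain a representation $r_R:G_{\Qp}\to\GL_2(R)$.

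\begin{proposition}\label{prop:univ}
The reduction of $r_R$ is $\rb$, and the normalisation of $r_R$ is the universal normalised deformation of $\rb$.
\end{proposition}
\begin{proof}
If $x\in\F((t))$ and $m,m'\in\F^\times$, then any pole of $m\varphi(x)-m'x$ has order divisible by $p$. By Proposition \ref{prop:PG}, the reduction of $r_R$ is an extension of $\chi_2$ by $\chi_1$ with $P_{12}=t^{-a}$, and so it is non-split. As $\h^1(\Qp,\chi_1\chi_2^{-1})$ is a line, it is isomorphic to $\rb$.

Genericity gives $\h^0(\Qp,\ad\rb)=\h^2(\Qp,\ad\rb)=0$. The universal ring is therefore a power series ring over $W$ in three variables, and it suffices to prove injectivity on tangent spaces. Suppose that the specialisation $(u,\ell,y)=\epsilon(\dot u,\dot\ell,\dot y)$ over $\F[\epsilon]$ is a twist of the trivial deformation. Then it has a $\varphi$-stable line spanned by some $(1,\epsilon x)$. This means
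\[
\nu\dot y\,t^{-b}+m_2\varphi(x)=m_1x,
\]
so $\dot y=0$. The specialisation is now upper triangular. Since $\chi_1\ne\chi_2$, the ratio of its diagonal characters must be $\chi_1\chi_2^{-1}$. By Proposition \ref{prop:PG}(iv), there is then $x'\in\F((t))$ with $(\varphi-1)x'=2\dot u$ and $(\gamma-1)x'=2\dot\ell$. The first equation forces $x'$ to be constant, so $\dot u=\dot\ell=0$.
\end{proof}

Normalised deformations of $\rb$ over $\cO$ thus correspond to points $x=(u,\ell,y)\in\m^3$; we denote them by $r_x$. We write $(\dot u,\dot\ell,\dot y)$ for the induced co-ordinates on $\h^1(\Qp,\ad\rb)$.

\subsection{Overconvergence}\label{sec:oc}
Fix $x=(u,\ell,y)\in\m^3$, and put
\[
s=\frac{\min(1,v_p(\ell),v_p(y))}{p-1}.
\]
Choose $\lambda\in E$ with $v_p(\lambda)=s$. Specialise $P$ and $G$ at $x$, and rescale the basis so that $e_{12}$ is multiplied by $\lambda^a$ and $e_{21}$ by $\lambda^{-a}$. We keep the names $P$ and $G$. A term of depth $w$ now has a coefficient of valuation at least $ws$.

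\begin{lemma}\label{lem:oc}
The matrix $G$ converges and is invertible for $0<v_p(t)\le s$, and $P$ converges and is invertible for $0<v_p(t)\le s/p$. If $t=\lambda\tau$, then on the circle $v_p(\tau)=0$ we have
\begin{equation}\label{eq:G}
G\equiv1+\ell H+\lambda^{p-1}\alpha\tau^be_{12}+\beta y\,\tau^ae_{21}\pmod{\lambda^{2(p-1)}}.
\end{equation}
\end{lemma}
\begin{proof}
Let $v_p(t)=s'$. A term of depth $w$ and exponent $n$ has valuation at least $ws+ns'$.

If $s'\le s$, this is at least $(w+n)s'$, which is $(p-1)s'$ times the degree. The claims about $G$ follow from Proposition \ref{prop:PG}(ii). If $s'\le s/p$, it is at least $(pw+n)s'$. The terms of $P-P_0$ have $w>0$ and $n\ge-(p+1)w/2$, so these valuations are positive and tend to infinity.
\end{proof}

By (P2), the matrices $P$ and $G$ describe $D^\dagger_{\rm rig}$ of a twist of $r_x$.

\section{The local rigidity theorem}

\subsection{Statement of the theorem}
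For $j\in\F_p$, let $N_j\subset\h^1(\Qp,\ad\rb)$ be the plane $\dot y+j\dot\ell=0$.

\begin{theorem}\label{thm:local}
Let $p\geq5$, let $\rb$ be generic, and let $x=(u,\ell,y)$ and $x'$ be points of $\m^3$.
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(i)] If $r_x$ is admissible, then $\ell,y\in p\cO$, and the image of $\ell/p$ in $\F_E$ lies in $\F_p$.
\item[(ii)] If $\ell,y\in p\cO$, then $\Sen(r_x)\equiv(\ell/p)^2+y/p\pmod{p\cO}$.
\item[(iii)] Suppose that $r_x$ and $r_{x'}$ are admissible, that $\Sen(r_x)=\Sen(r_{x'})$, and that $x\equiv x'\pmod{\varpi^n}$. Then the reduction of $(x'-x)/\varpi^n$ lies in $N_j\otimes\F_E$ for some $j\in\F_p$.
\end{itemize}
\end{theorem}

As $P$ and $G$ are upper triangular modulo $I$, this contains Theorem \ref{thm:C}.

\subsection{Crystalline periods}\label{sec:dwork}
We keep the notation of \S\ref{sec:oc}.

\begin{lemma}\label{lem:Z}
If $r_x$ is admissible, there is a non-zero matrix $Z$ of analytic functions on $0<v_p(t)\le s$, and an integer $m$, such that $Z^2=0$ and
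\begin{equation}\label{eq:Z}
G\,\gamma(Z)\,G^{-1}=(1+p)^mZ.
\end{equation}
\end{lemma}
\begin{proof}
Let $V$ be a twist of $r_x$ that is semistable over $\Qp(\mu_p)$, and $D$ its $(\varphi,N)$-module over that field. This is a two-dimensional $E$-vector space. Enlarging $E$, choose a $\varphi$-stable line in $\ker N$, and an endomorphism of $D$ whose kernel and image are this line. It has square zero, commutes with $N$, and is a $\varphi$-eigenvector in $\mathrm{End}(D)$. So it lies in $D_{\rm cris}$ of $\mathrm{End}(V)=\mathrm{End}(r_x)$ over $\Qp(\mu_p)$.

Apply (P3) and multiply by a power $\Lambda^m$ to clear denominators. We get a non-zero matrix $Z$ over the Robba ring that satisfies $Z^2=0$, equation \eqref{eq:Z}, and $\varphi(Z)=cP^{-1}ZP$ for some $c\in E^\times$.

Suppose $Z$ converges for $0<v_p(t)\le s'$, with $s'\le s/p$. By Lemma \ref{lem:oc}, so does $\varphi(Z)$. Now $\varphi$ is a finite \'etale map from this annulus onto $0<v_p(t)\le ps'$. Taking the trace shows that $Z$ converges on the larger annulus. After finitely many steps we reach $s$.
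\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(i)]
Scale $Z$ to have Gauss norm one on the circle $v_p(\tau)=0$. Its reduction $\bar Z\in M_2(\F_E[\tau^{\pm1}])$ is non-zero and has square zero. Let $\bar p,\bar\ell,\bar y\in\F_E$ be the reductions of $p/\lambda^{p-1}$, $\ell/\lambda^{p-1}$ and $y/\lambda^{p-1}$. By the definition of $s$, they are not all zero.

Subtract $Z$ from both sides of \eqref{eq:Z}, divide by $\lambda^{p-1}$ and reduce. By Lemma \ref{lem:gamma}(i) and \eqref{eq:G}, we obtain
\begin{equation}\label{eq:ode}
(\tau^{p-1}+\bar p)\,\tau\frac{d\bar Z}{d\tau}+\big[\,\bar\ell H+\alpha\tau^be_{12}+\beta\bar y\,\tau^ae_{21},\ \bar Z\,\big]=m\bar p\,\bar Z.
\end{equation}
Let $Z_0\tau^n$ be the lowest term of $\bar Z$, so $Z_0$ is a non-zero nilpotent matrix. The coefficient of $\tau^n$ in \eqref{eq:ode} reads
\begin{equation}\label{eq:ind}
\bar\ell\,[H,Z_0]=(m-n)\,\bar p\,Z_0.
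\end{equation}

Suppose that $\bar p=0$. A non-zero nilpotent matrix does not commute with $H$, so $\bar\ell=0$, and hence $\bar y\ne0$. Put $T=\mathrm{diag}(\tau^{(b-a)/2},1)$ and $Z_1=T^{-1}\bar ZT$. Then \eqref{eq:ode} becomes
\[
\tau^p\frac{dZ_1}{d\tau}+\big[\,\tau^{(p-1)/2}(\alpha e_{12}+\beta\bar y\,e_{21})+\tfrac{b-a}2\tau^{p-1}e_{11},\ Z_1\big]=0.
\]
The lowest coefficient of $Z_1$ is a non-zero nilpotent matrix, and by this equation it commutes with the regular semisimple matrix $\alpha e_{12}+\beta\bar y\,e_{21}$. This is impossible.

So $\bar p\ne0$, which means that $\ell,y\in p\cO$. The image of $\ell/p$ is $\bar\ell/\bar p$. If this is non-zero, then \eqref{eq:ind} makes $Z_0$ a nilpotent eigenvector of $[H,-]$. Its eigenvalue must be $\pm2$, so $\bar\ell/\bar p=\pm(m-n)/2\in\F_p$.
\end{proof}

\subsection{Sen weights}
\begin{proof}[Proof of Theorem \ref{thm:local}(ii)]
Here $s=1/(p-1)=v_p(t_1)$. For $n\ge1$, let $D_n=(E\otimes\Qp(\mu_{p^n}))^2$, with $\gamma$ acting semilinearly through $G(t_n)$. For $n\ge2$, the matrix $P(t_n)$ is defined and invertible by Lemma \ref{lem:oc}, and \eqref{eq:comm} gives
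\[
P(t_n)\,G(t_{n-1})=G(t_n)\,\gamma(P(t_n)).
\]
Thus $D_n$ is obtained from $D_{n-1}$, and hence from $D_1$, by extension of scalars. On $D_1$ the action of $\gamma$ is linear. By (P4), the Sen operator of our twist of $r_x$ is therefore $\log G(t_1)/\log(1+p)$.

Embed $\Qp(\mu_p)$ in $E$ and take $\lambda=t_1$. By \eqref{eq:G} at $\tau=1$, this operator is congruent modulo $p$ to
\[
\begin{pmatrix}\ell/p&-\alpha\\ \beta y/p&-\ell/p\end{pmatrix}.
\]
The result follows, as $\alpha\beta=-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(iii)]
By (P5), the function
\[
f(u,\kappa,\eta)=\Sen(r_{(u,p\kappa,p\eta)})-\kappa^2-\eta
\]
is a power series converging for $|u|<1$ and $|\kappa|,|\eta|\le1$. By (ii), applied over every $E$, it is bounded there by $|p|$. So all its coefficients are divisible by $p$.

By (i) we may write $x=(u,p\kappa,p\eta)$ and $x'=(u',\ell',y')=(u',p\kappa',p\eta')$. The triples $(u,\kappa,\eta)$ and $(u',\kappa',\eta')$ are integral and differ by an element of $(\varpi^n/p)\cO^3$. The two values of $f$ therefore agree modulo $\varpi^n$. Multiplying $\Sen(r_{x'})-\Sen(r_x)=0$ by $p$, we find
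\[
(\kappa+\kappa')(\ell'-\ell)+(y'-y)\equiv0\pmod{p\varpi^n}.
\]
Take $j$ to be the image of $\kappa+\kappa'$, which lies in $\F_p$ by (i).
\end{proof}

\section{Auxiliary primes}\label{sec:aux}
Let $p\ge7$ split completely in $L$, and let $\rhob:G_{L,S}\to\GL_2(\F)$ satisfy (G1). Let $\chi$ be a trivial or quadratic character of $G_{L,S}$. Put $M=\ad\rhob\otimes\chi$, with Tate dual $M^*=M(1)$. Every prime below is chosen from an infinite set, so we can always avoid a given finite set.

\subsection{Nice primes}
Let $K/L$ be the extension cut out by $\rhob$, $\chi$ and $\omega$. The commutator subgroup of $\Gal(K/L)$ is $\SL_2(\F)$, and it has index prime to $p$. Take an element on which $\omega$ is a generator $q$ of $\F_p^\times$, square it, and multiply by a suitable element of $\SL_2(\F)$. This gives $\sigma\in\Gal(K/L)$ such that $\chi(\sigma)=1$, $\omega(\sigma)=q^2\ne\pm1$, and $\rhob(\sigma)$ is a scalar multiple of $\mathrm{diag}(q,q^{-1})$.

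A \emph{nice prime} is a prime $v\notin S$ of $L$, together with a prime of the fixed field $K^\sigma$ that has degree one over $v$ and Frobenius $\sigma$. We compute densities in $K^\sigma$. Nice primes are level-raising primes at which $\chi$ is trivial.

At a nice prime, $M=\F\oplus\F(1)\oplus\F(-1)$ and $M^*=\F(1)\oplus\F\oplus\F(2)$. Only $\F$ and $\F(1)$ contribute to $\h^1$. Each contributes a line, and the first is the unramified subspace. A class $h$ with values in $M$ or $M^*$ thus has two co-ordinates at $v$:
\begin{itemize}\setlength{\itemsep}{0pt}
\item its value $h(v)$ on Frobenius, taken in the $\sigma$-coinvariants, which we identify once and for all with $\F$;
\item its ramified part $\partial_vh\in\F$.
\end{itemize}
We normalise the maps $\partial_v$ so that the local Tate pairing is
\[
\langle h,\phi\rangle_v=h(v)\cdot\partial_v\phi+\partial_vh\cdot\phi(v).
\]
The condition $h(v)=0$ makes sense at any level-raising prime where $\chi$ is trivial. It is the derivative of \eqref{eq:st}.

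\begin{lemma}\label{lem:cheb}
Let $h_1,\dots,h_m\in\h^1(L,M)$ be linearly independent over $\F$, and likewise $\phi_1,\dots,\phi_n\in\h^1(L,M^*)$. As $v$ runs over nice primes, the tuple $(h_i(v),\phi_j(v))_{i,j}$ is equidistributed in $\F^{m+n}$.
\end{lemma}
\begin{proof}
We have $\h^1(\SL_2(\F),\ad)=0$ \cite[Lem.\ 2.48]{DDT}, so the classes stay independent on $G_K$. As an $\F_p[\SL_2(\F)]$-module, $\ad$ is simple with endomorphism ring $\F$. Since $\omega\ne1$, it follows that $M$ and $M^*$ are non-isomorphic simple $\F_p[G_L]$-modules with endomorphism ring $\F$. Hence the classes give a surjection $G_K\to M^m\times(M^*)^n$. We conclude by the Chebotarev density theorem.
\end{proof}

\subsection{Selmer groups}
For a finite set $Q$ of level-raising primes at which $\chi$ is trivial, put
\[
H_Q=\{h\in\h^1(G_{L,S\cup Q},M):h(v)=0\text{ for all }v\in Q\}.
\]
Its dual Selmer group $H_Q^\perp$ consists of the $\phi\in\h^1(G_{L,S\cup Q},M^*)$ that are locally trivial at $S$ and satisfy $\phi(v)=0$ for $v\in Q$. By the Greenberg--Wiles formula \cite[Thm.\ 2.19]{DDT},
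\begin{equation}\label{eq:GW}
\dim H_Q-\dim H_Q^\perp=e:=\sum_{v\in S}\big(\dim\h^1(L_v,M)-\dim\h^0(L_v,M)\big).
\end{equation}

\begin{lemma}[cf.\ \cite{KLR}]\label{lem:raise}
Let $\Sigma\supset S$ be finite and $\xi\in\bigoplus_{v\in\Sigma}\h^1(L_v,M)$. There is a finite set $T$ of nice primes outside $\Sigma$, and a class $h\in\h^1(G_{L,\Sigma\cup T},M)$ with localisation $\xi$, such that for all $v\in T$ we have $h(v)=0$ and $f(v)=0$ for every $f\in\h^1(G_{L,\Sigma},M)$.
\end{lemma}
\begin{proof}
Consider the functional $\psi(\phi)=\sum_{v\in\Sigma}\langle\xi_v,\phi\rangle_v$ on $\h^1(G_{L,\Sigma},M^*)$. If $\psi=0$, we may take $T=\varnothing$ by Poitou--Tate duality. Otherwise, let $\mathcal{C}$ be the set of nice $v\notin\Sigma$ such that
\[
f(v)=0\ \text{ for all }f\in\h^1(G_{L,\Sigma},M),\qquad\phi(v)=\psi(\phi)\ \text{ for all }\phi\in\h^1(G_{L,\Sigma},M^*).
\]
It has positive density by Lemma \ref{lem:cheb}. For each $v\in\mathcal{C}$, Poitou--Tate duality provides:
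\begin{itemize}\setlength{\itemsep}{0pt}
\item a class $h_v\in\h^1(G_{L,\Sigma\cup\{v\}},M)$ with localisation $\xi$ at $\Sigma$, and $\partial_vh_v=-1$;
\item a class $\phi_v\in\h^1(G_{L,\Sigma\cup\{v\}},M^*)$ that is locally trivial at $\Sigma$, with $\partial_v\phi_v=1$.
\end{itemize}
If $v,v'\in\mathcal{C}$ are distinct as primes of $L$, the reciprocity law for $h_{v'}$ and $\phi_v$ gives $h_{v'}(v)=\phi_v(v')$.

There is $c\in\F$ such that $\mathcal{C}_1=\{v\in\mathcal{C}:h_v(v)=c\}$ has positive upper density. Choose $v_1,\dots,v_n\in\mathcal{C}_1$, distinct as primes of $L$. By considering ramification, the $h_{v_i}$ are independent modulo $\h^1(G_{L,\Sigma},M)$, and the $\phi_{v_i}$ are independent modulo $\h^1(G_{L,\Sigma},M^*)$. By Lemma \ref{lem:cheb}, the $v'\in\mathcal{C}$ with
\[
(h_{v_i}(v'),\phi_{v_i}(v'))\ne(-c,-c)\quad\text{for all }i
\]
have density $(1-|\F|^{-2})^n$ in $\mathcal{C}$. For large $n$, infinitely many elements of $\mathcal{C}_1$ lie outside this set. So there are distinct $v,v'\in\mathcal{C}_1$ with $h_v(v')=h_{v'}(v)=-c$. Take $T=\{v,v'\}$ and $h=\frac12(h_v+h_{v'})$.
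\end{proof}

\begin{lemma}\label{lem:cut}
Let $\phi\in H_Q^\perp$, and let $v\notin Q$ be a nice prime with $\phi(v)\ne0$. If $h\in\h^1(G_{L,S\cup Q\cup\{v\}},M)$ satisfies $h(v')=0$ for all $v'\in Q$, then $h\in H_Q$. In particular $H_{Q\cup\{v\}}=\{h\in H_Q:h(v)=0\}$.
\end{lemma}
\begin{proof}
The reciprocity law for $h$ and $\phi$ reduces to $\partial_vh\cdot\phi(v)=0$.
\end{proof}

\begin{proposition}\label{prop:position}
Let $U\subset\bigoplus_{v|p}\h^1(L_v,M)$ be a subspace of dimension at least $e$. There is a finite set $Q$ of nice primes such that localisation maps $H_Q$ isomorphically onto $U$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:raise} successively to the elements of a basis of $U$, extended by zero at the other places of $S$ and at the primes already chosen. At each step the earlier classes stay in the Selmer group. We obtain $Q$ and a subspace $U'\subset H_Q$ mapping isomorphically onto $U$.

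If $U'\ne H_Q$, then by \eqref{eq:GW} there is a non-zero $\phi\in H_Q^\perp$. By Lemma \ref{lem:cheb}, choose a nice $v$ such that $\phi(v)\neq0$ and the functional $h\mapsto h(v)$ vanishes on $U'$ but not on $H_Q$. By Lemma \ref{lem:cut}, we have $U'\subset H_{Q\cup\{v\}}\subsetneq H_Q$. We repeat this until the Selmer group is $U'$.
\end{proof}

\section{Congruence classes in all weights}

\subsection{Rigidity of base change}\label{sec:rigidity}
We work in the setting of Theorem \ref{thm:A}, and apply \S\ref{sec:aux} with $L=F^+$ and $\chi$ the character of $F/F^+$. For $v|p$, this character is locally trivial. So $\h^1(F_v^+,M)$ has co-ordinates $(\dot u,\dot\ell,\dot y)$ and contains the planes $N_j$.

\begin{definition}\label{def:transverse}
The set $Q$ is \emph{transverse} if, for each of the $p^g$ tuples $(j_v)_{v|p}$ of elements of $\F_p$,
\[
\{h\in H_Q:\ \mathrm{loc}_v(h)\in N_{j_v}\text{ for all }v|p\}=0.
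\]
\end{definition}

\begin{theorem}\label{thm:galois}
Suppose that $Q$ is transverse. Let $\rho:G_F\to\GL_2(\cO)$ be a normalised admissible lift of $\rhob|_{G_F}$ of type $Q$, such that $\Sen(\rho|_{G_{F_v}})=\Sen(\rho|_{G_{F_{v^c}}})$ for all places $v|p$ of $F$. Then $\rho^c\cong\rho$.
\end{theorem}
\begin{proof}
Let $R_F$ be the deformation ring of $\rhob|_{G_{F,S\cup Q}}$. As $\rhob$ is a representation of $G_{F^+}$, conjugation by $c$ induces an involution $c^*$ of $R_F$. The representations $\rho$ and $\rho^c$ correspond to maps $x$ and $x'=x\circ c^*$ from $R_F$ to $\cO$.

Suppose $x\ne x'$, and let $n\geq1$ be maximal with $x\equiv x'\pmod{\varpi^n}$. The reduction of $(x'-x)/\varpi^n$ is a non-zero $W$-derivation $R_F\to\F_E$, and $c^*$ changes its sign. It therefore defines a non-zero class
\[
h\in\h^1(G_{F,S\cup Q},\ad\rhob)^{c=-1}\otimes\F_E=\h^1(G_{F^+,S\cup Q},M)\otimes\F_E.
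\]
Both $\rho$ and $\rho^c$ satisfy \eqref{eq:st} at the places above $Q$, so $h\in H_Q\otimes\F_E$.

At a place $v|p$ of $F$, the restrictions of $\rho$ and $\rho^c$ are admissible lifts of the same generic representation. They are congruent modulo $\varpi^n$ and have the same value of $\Sen$. By Theorem \ref{thm:local}(iii), we have $\mathrm{loc}_v(h)\in N_{j_v}\otimes\F_E$ for some $j_v\in\F_p$. This contradicts transversality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
(i) Write $r_\pi=\rho\otimes\psi$, with $\rho$ normalised. By Lemma \ref{lem:aut} and Theorem \ref{thm:galois}, we have $\rho^c\cong\rho$. Hence $r_\pi^c\cong r_\pi\otimes\psi^c\psi^{-1}$. The character $\psi^c\psi^{-1}$ occurs in $r_\pi^c\otimes r_\pi^\vee$, so it is de Rham, and comes from an algebraic Hecke character $\theta$. By strong multiplicity one, $\pi^c\cong\pi\otimes\theta$.

The restriction of $\theta$ to the id\`eles of $F^+$ has trivial $p$-adic avatar, so it is trivial. The map $x\mapsto x^c/x$ on the id\`ele class group of $F$ has as kernel the id\`ele class group of $F^+$, and identifies the compact quotient with a closed subgroup. Extending a character from this subgroup, we can write $\theta=\eta^c\eta^{-1}$ for a Hecke character $\eta$. Then $\pi\otimes\eta^{-1}$ is invariant under $c$, and so is a base change from $F^+$ by \cite{Lan}.

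(ii) We compute $e$ in \eqref{eq:GW}. Each $v|p$ contributes $3$. The other finite places of $S$ contribute $\dim\h^2(F_v^+,M)$, which is zero by (G3) for $F$. At a real place, complex conjugation acts on $M$ with eigenvalues $-1,1,1$, so the contribution is $-2$. Thus $e=g$.

Apply Proposition \ref{prop:position} with $U$ the sum, over $v|p$, of the lines $\dot u=\dot\ell=0$. Such a line meets every plane $N_j$ trivially, so the resulting set $Q$ is transverse.
\end{proof}

\subsection{Failure of level raising}\label{sec:failure}
\begin{proof}[Proof of Theorem \ref{thm:B}]
We apply \S\ref{sec:aux} with $\chi=1$. Let $(R_Q,\m_Q)$ be the ring classifying normalised deformations of type $Q$. Its tangent space is $H_Q$. For $v|p$, let $\ell_v,y_v\in\m_Q$ be the images of the local co-ordinates. We will find $Q$ such that:
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(a)] $\m_Q$ is generated by $p$ and the elements $\ell_v,y_v$;
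\item[(b)] $p\in\m_Q^2$.
\end{itemize}
This is enough. An admissible lift of type $Q$ would give a map $R_Q\to\cO$, which sends $\m_Q$ into $p\cO$ by (a) and Theorem \ref{thm:local}(i). Then (b) would give $p\in p^2\cO$. The last assertion of the theorem follows by Lemma \ref{lem:aut}.

Let $L$ have $r_1$ real and $r_2\geq 1$ complex places. In \eqref{eq:GW}, the finite places contribute $3[L:\Q]$ in total, each complex place contributes $-3$, and each real place $-1$ or $-3$. So
\[
0\le e\le2r_1+3r_2<2[L:\Q].
\]
By Proposition \ref{prop:position}, there is $Q_0$ such that $H_{Q_0}$ has dimension $e+1$ and the $2[L:\Q]$ functionals $\dot\ell_v,\dot y_v$ have no common non-trivial zero on it. By Nakayama's lemma, (a) holds for every $Q$ with $H_Q=H_{Q_0}$. If (b) holds for $Q_0$, we are done.

If not, there is a $W$-algebra map $R_{Q_0}\to W/p^2$, that is, a normalised lift $\rho_2$ of type $Q_0$ modulo $p^2$. By \eqref{eq:GW}, there is a non-zero $\phi\in H_{Q_0}^\perp$. We claim that there is a nice prime $v\notin Q_0$ such that
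\[
\phi(v)\ne0,\qquad h(v)=0\ \text{ for all }h\in H_{Q_0},\qquad\rho_2\text{ does not satisfy \eqref{eq:st} at }v.
\]
The first two conditions can be met by Lemma \ref{lem:cheb}. Let $K'/K$ be cut out by $\phi$, $H_{Q_0}$ and $\rho_2$. Then $\Gal(K'/K)$ is a sum of copies of $M$ and $M^*$, so $\Gal(K'/L)$ has no quotient of order $p$. Hence $K'$ does not contain $\mu_{p^2}$. We may therefore vary $q_v$ modulo $p^2$ while fixing the Frobenius in $K'$. As $q_v\not\equiv\pm1\pmod p$, this changes $(1+q_v)^2/q_v$ modulo $p^2$, and the claim follows.

Put $Q=Q_0\cup\{v\}$. By Lemma \ref{lem:cut} we have $H_Q=H_{Q_0}$, so (a) holds. If (b) failed, there would be a normalised lift $(1+ph)\rho_2$ of type $Q$ modulo $p^2$, for some $h\in\h^1(G_{L,S\cup Q},M)$. Since both lifts satisfy \eqref{eq:st} at $Q_0$, we have $h(v')=0$ for $v'\in Q_0$. Lemma \ref{lem:cut} gives $h\in H_{Q_0}$, so $h(v)=0$. But then $\rho_2$ also satisfies \eqref{eq:st} at $v$, contrary to the choice of $v$.
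\end{proof}

\end{document}
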